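\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\PP}{\mathcal{P}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\CC}{\mathbf{C}}

\title{Mader's path-packing theorem in infinite graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Joó extended the Lovász--Cherkassky theorem to infinite graphs and conjectured similar extensions of the theorems of Gallai and Mader on packing $T$-paths, which need no parity assumption. We prove the structural form of Mader's $S$-paths theorem for all graphs with at most $\aleph_2$ vertices and, assuming the generalized continuum hypothesis, for graphs of any size. In the same range we obtain strongly maximal systems of edge-disjoint, vertex-disjoint and internally disjoint $T$-paths.
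\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivation}
A min-max theorem says little about an infinite graph if it is read as an equality of cardinals. Erdős proposed to keep instead the complementary slackness conditions, which describe how an optimal packing meets an optimal cover. Aharoni carried this out for the theorems of König and Tutte \cite{AhK,AhT}, and Aharoni and Berger for that of Menger \cite{AB}. The packings in these theorems are \emph{strongly maximal}: every packing $\QQ$ satisfies $|\QQ\setminus\PP|\le|\PP\setminus\QQ|$, where $\PP$ is the packing in question. Such optima need not exist in general, not even for matchings in $3$-uniform hypergraphs \cite{HR}.

Matchings and Menger's paths are both special cases of packings of \emph{$T$-paths}, that is, paths between distinct vertices of a set $T$ with no inner vertex in $T$. For finite graphs these problems were solved by Gallai \cite{Ga} and Mader \cite{MaA,MaH}. In inner Eulerian graphs the edge-disjoint problem has the simpler answer of Lovász and Cherkassky \cite{Lo,Ch}, which Joó extended first to countable and then to arbitrary graphs \cite{J1,J2}. Both of his papers ask for the general theorems. The basic question is the following.

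\begin{conjecture}[{Joó, \cite[Conjecture 1.5]{J1}}]\label{c:Joo}
For every graph $G$ and every $T\subseteq V(G)$ there is a strongly maximal system of edge-disjoint $T$-paths. The same holds for vertex-disjoint and for internally disjoint $T$-paths.
\end{conjecture}

To our knowledge, the published progress consists of the special cases just mentioned.

\subsection{The main result}
All three problems are contained in Mader's $S$-paths problem. An \emph{instance} $I=(G,c)$ is a simple graph $G=(V,E)$ with a colouring $c$ of a set $T\subseteq V$ of \emph{terminals}. An \emph{$S$-path} is a $T$-path whose ends have different colours, and a \emph{packing} is a set of vertex-disjoint $S$-paths.

A \emph{cover} consists of a set $Z\subseteq V$ and a colouring $c'$ of a subset of $V\setminus Z$ that extends $c$ on $T\setminus Z$. The vertices coloured by $c'$ are the \emph{ports}. The \emph{cells} are the components of the graph obtained from $G-Z$ by deleting all edges between ports of equal colour. A \emph{segment} is a path in $G-Z$ that joins two ports of different colours and contains no other port. Every segment lies in a cell, and every $S$-path avoiding $Z$ contains a segment.

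\begin{theorem}[Mader, \cite{MaH}]\label{t:Mader}
In a finite instance, the largest size of a packing is the least value $|Z|+\sum_K\lfloor n_K/2\rfloor$ of a cover. Here $K$ runs over the cells and $n_K$ is the number of ports in $K$.
\end{theorem}

Our main result is the structural form of this theorem.

\begin{theorem}[Infinite Mader theorem]\label{t:main}
Let $I$ be an instance such that
\begin{equation}\tag{$*$}\label{gch}
2^\lambda=\lambda^+\text{ for every uncountable cardinal $\lambda$ with }\lambda^+<|V|.
\end{equation}
Then $I$ has a packing $\PP$ and a cover $(Z,c')$ with the following properties.
\begin{enumerate}
\item Every vertex of $Z$ lies on a path of $\PP$.
\item Every path of $\PP$ contains either exactly one vertex of $Z$ and no segment, or exactly one segment and no vertex of $Z$.
\item In each cell, at most one port is not an end of a segment contained in a path of $\PP$.
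\end{enumerate}
\end{theorem}

Condition \eqref{gch} is vacuous if $|V|\le\aleph_2$, and it always holds under the generalized continuum hypothesis (GCH).

\begin{corollary}\label{c:main}
All three parts of Conjecture \ref{c:Joo} hold for graphs with at most $\aleph_2$ vertices and edges. Under GCH they hold for all graphs.
\end{corollary}

In particular, if ZFC is consistent then it does not refute Conjecture \ref{c:Joo}. We have not been able to remove \eqref{gch} for larger graphs. It enters only through Lemma \ref{l:blocks}.

\subsection{Difficulties compared to the earlier theorems}
As in \cite{AB}, we first remove a maximal \emph{wave}, a part of the graph on which the problem is solved optimally, and then cover all terminals of the rest. Our waves are infinite versions of the Gallai--Edmonds type decomposition of Sebő and Szegő \cite{SS}.

The main danger is that a path under construction becomes a ray. Aharoni and Berger avoid this by finding, for a given vertex, a finite path whose deletion does no harm \cite[Section 6]{AB}. Their argument needs that any two waves can be united, and this fails here. For example, a ray of differently coloured terminals can be matched in two ways, and the two resulting waves are incompatible.

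We therefore begin with a relaxed solution in which rays are allowed, and we consider only finite changes of it. The waves that arise from such changes are compatible. This lets us adapt the tree argument of \cite{AB}, including its bounded vertices, to turn a given ray into a path. We cannot show that deleting this path does no harm. We maintain a weaker property instead: the rest of the graph splits into countable pieces, each an elementary substructure of a well-behaved instance. A reflection argument shows that this property survives every step.

The partition into countable pieces rests on a pressing-down argument in the tradition of \cite{ANS,AhK} and on singular compactness \cite{Sh}, arranged as in \cite{J2}. We do not use the infinite theorems quoted above.

\subsection{The structure of the paper}
Sections \ref{s:not} and \ref{s:pre} contain notation and preliminaries. In Section \ref{s:waves} we define waves and reduce Theorem \ref{t:main} to the Perfect packing theorem. Section \ref{s:aug} relates waves to finite augmentations. Section \ref{s:blocks} gives the partition into countable blocks, and Section \ref{s:ray} shows how to turn a ray into a path. The proof is completed in Section \ref{s:proof}. Section \ref{s:out} lists what remains open.

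\section{Notation}\label{s:not}

\subsection{Graph theory}
For an instance $I$ and any set $M$, we write $I\cap M$ and $I-M$ for the subinstances induced by $V\cap M$ and $V\setminus M$. To \emph{colour} a vertex is to make it a terminal. A \emph{leaf at $v$} is a new terminal adjacent only to $v$. Paths are finite, and $xPy$ is the subpath of $P$ between $x$ and $y$.

A \emph{stub} is a possibly trivial path that starts at a terminal and contains no other terminal. Its \emph{colour} is that of this terminal, and its last vertex is its \emph{tip}. A \emph{system} is a set of disjoint $S$-paths and stubs. It \emph{covers} the vertices on its paths and \emph{misses} the others. A packing is \emph{perfect} if it covers $T$.

A \emph{reduction} of $I$ is a pair $(\PP,R)$, where $R$ is an instance on an induced subgraph of $G$ and $\PP$ is a system covering $T$, such that:
\begin{itemize}
\item the tips of $\PP$ are exactly the terminals of $R$, each coloured like its stub;
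\item $\PP$ has no other vertex in $R$.
\end{itemize}
We call $R$ the \emph{remainder}. Reductions are composed by prolonging stubs. In the same way, a reduction and a perfect packing of its remainder give a perfect packing of $I$. If every path of $\PP$ lies inside or outside a set $M$, then $(\PP,R)$ restricts to reductions of $I\cap M$ and $I-M$. This is the case when $M$ is an elementary submodel containing $(\PP,R)$.

\subsection{Set theory and elementary submodels}
We use clubs, stationary sets and Fodor's lemma as in \cite{Je}, and refer to \cite{So} for elementary submodels. Fix a regular cardinal $\theta$ that is large compared to the given instance, and a regular cardinal $\Theta$ that is large compared to $\theta$. A \emph{model} is an elementary submodel of $H(\Theta)$ containing $\theta$ and a fixed well-order of $H(\theta)$. A \emph{$\mu$-chain} is an increasing continuous sequence $\langle M_\alpha:\alpha<\mu\rangle$ of models of size less than $\mu$ with $\langle M_\beta:\beta\le\alpha\rangle\in M_{\alpha+1}$ for all $\alpha$.

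The letter $\CC$ always denotes a club of countable elementary submodels of $H(\theta)$. If $M$ is a countable model and $\CC\in M$, then $M\cap H(\theta)\in\CC$. The sets $M\cap H(\theta)$, where $M$ is a countable model containing a given parameter, include a club.

\section{Preliminaries}\label{s:pre}
Theorem \ref{t:Mader} is often stated for partitions $U_0,\dots,U_n$ of $V$, as in \cite{Sc1}. To obtain our form, let $Z=U_0$, take as ports the terminals outside $Z$ and the ends of the edges between distinct classes among $U_1,\dots,U_n$, and colour the ports so that these edges become monochromatic. We also need the matroid property of packings.

\begin{theorem}[{\cite[Theorem 73.5]{Sc2}}]\label{t:matroid}
In a finite instance, the terminals covered by any given packing are covered by some maximum packing.
\end{theorem}

The next exchange step is modelled on \cite{Sc1}.

\begin{lemma}[Switching]\label{l:switch}
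Let $\PP,\QQ$ be systems, and let $t$ be a terminal that is missed by $\PP$ and lies on $Q\in\QQ$. Let $x$ be the first vertex of $Q$, starting from $t$, that is covered by $\PP$, say $x\in P\in\PP$.
\begin{enumerate}[label=(\alph*)]
\item If $P$ is a stub whose colour is not $c(t)$, then $tQx$ and the part of $P$ up to $x$ form an $S$-path. Replacing $P$ by it is called \emph{joining}.
\item Otherwise $P$ can be replaced by the union of $tQx$ and a subpath of $P$ so that exactly one terminal of $P$ becomes uncovered and the number of edges outside $\QQ$ decreases. An $S$-path is replaced by an $S$-path, and a stub by a stub with the same tip and colour. This is called \emph{switching}.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) is clear. If $P$ contains a terminal $a$ of colour $c(t)$, discard $aPx$. This subpath has an edge outside $\QQ$, since otherwise $Q$ would contain $a$. In the remaining case $P$ is an $S$-path with no end of colour $c(t)$. If $x$ is an end of $P$, keep only $x$; the edge of $P$ at $x$ is not in $\QQ$. If $x$ is an inner vertex, then one of the two edges of $P$ at $x$ is not in $\QQ$, and we discard that side.
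\end{proof}

\section{Reduction to the Perfect packing theorem}\label{s:waves}

\subsection{Waves}
Let $W\subseteq V$, and let $c'$ be a colouring of a subset of $W$ that extends $c$ on $T\cap W$. Define ports and cells in $G[W]$ as for covers, and regard each cell $K$ as an instance whose terminals are its ports. A \emph{witness} in $K$ is a system in this instance that covers all ports and has exactly one stub. The \emph{root}, \emph{tip} and \emph{colour} of the witness are the first vertex, tip and colour of that stub. The cell is \emph{critical} if each port is the tip of a witness and each other vertex is the tip of witnesses of two different colours. We call $W$, with $c'$, a \emph{frame} if all its cells are critical.

An \emph{arc} from a cell $K$ to a vertex $x$ is given by a witness in $K$ such that either $x\notin K$ is adjacent to its tip, or $x$ is its root and its tip. In the second case the arc is a \emph{loop}. The arc has the root and the colour of the witness, and $x$ is its \emph{target}. If there is an arc of colour $\gamma$ from $K$ to $x$, then $K$ \emph{offers} $\gamma$ to $x$.

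Let $\Lambda(x)$ be the set of colours offered to $x$, together with $c(x)$ if $x\in T$. Thus $\Lambda(x)=\{c'(x)\}$ for a port, and $\Lambda(x)=\emptyset$ for the other vertices of $W$. Given a set of arcs, the \emph{suppliers} of $x$ are its arcs to $x$, together with $x$ itself if $x\in T$. A \emph{wave} is a frame with a set of arcs such that:
\begin{enumerate}[label=(W\arabic*)]
\item there is at most one arc from each cell;
\item each vertex $x$ has exactly $\min(2,|\Lambda(x)|)$ suppliers, and their colours are distinct;
\item there is no infinite sequence of distinct arcs $a_0,a_1,\dots$ in which the target of $a_{n+1}$ is always the root of $a_n$.
\end{enumerate}
A vertex $x$ with $|\Lambda(x)|\ge2$ is a \emph{separator}. The \emph{remainder} of the wave is the instance on the non-separators outside $W$, in which $x$ has colour $\gamma$ if $\Lambda(x)=\{\gamma\}$.

A cell without an arc is \emph{idle}. A \emph{runaway} is an infinite sequence of distinct arcs $a_0,a_1,\dots$ in which the target of $a_n$ is always the root of $a_{n+1}$. The cell of any $a_k$ in a runaway can be made idle: delete $a_k$, and replace every later $a_n$ by a loop at its root.

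Choose a witness in each idle cell, and in every other cell take the witness of its arc. A non-loop arc defines a path from its root to its target. Start at a vertex outside $W$, or at an end of an $S$-path of a chosen witness, and follow arcs backwards. By (W2) and (W3) we arrive at a terminal, and all ports on the way have its colour. Hence the separators and the $S$-paths of the witnesses extend to disjoint $S$-paths of $I$, and each terminal of the remainder is the tip of a stub of its colour. This system consists of the \emph{paths of the wave}. It misses a terminal only if the arcs lead from that terminal to the chosen root of an idle cell, possibly in zero steps, or form a runaway.

An instance is \emph{unhindered} if none of its waves has an idle cell, and \emph{loose} if it has no wave with $W\ne\emptyset$. It is \emph{good} if it has a reduction to a loose instance.

\begin{lemma}\label{l:max}
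Every instance has a wave with loose remainder. Every unhindered instance is good.
\end{lemma}
\begin{proof}
Let $\WW$ be a wave on $W$, and let $\WW'$ be a wave in its remainder. If a vertex of the remainder has neighbours in $W$, then it is a terminal of the remainder and these neighbours are ports of its colour. So the cells of $\WW$ and $\WW'$ are the cells of their union, and this union is a wave with the same remainder as $\WW'$.

We repeat this step transfinitely, taking unions at limit stages. These unions are waves, because (W2) is settled at some stage for each vertex, and a root receives its supplier no later than it joins the frame. The process ends with a loose remainder. In an unhindered instance the resulting wave has no idle cell and no runaway, so its paths form a reduction.
\end{proof}

\begin{theorem}[Perfect packing theorem]\label{t:perfect}
Every good instance satisfying \eqref{gch} has a perfect packing.
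\end{theorem}

\begin{proof}[Proof of Theorem \ref{t:main} from Theorem \ref{t:perfect}]
Take a wave with loose remainder $R$. Complete its stubs by a perfect packing of $R$, and let $\PP$ be the resulting packing. Let $Z$ be the set of separators, and let $c'$ colour the ports of the wave and the terminals of $R$. Each cell of this cover is a cell of the wave or lies in $R$. Properties (1)--(3) follow from the construction of the paths of a wave.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:main}]
The packing $\PP$ of Theorem \ref{t:main} is strongly maximal. Indeed, let $\QQ$ be a packing. A path of $\QQ\setminus\PP$ avoids $\PP\cap\QQ$. It contains either a vertex of $Z$, which then lies on a path of $\PP\setminus\QQ$, or two ports of one cell. If $k$ paths of $\PP\setminus\QQ$ have their segment in a cell, then at most $2k+1$ of its ports are missed by $\PP\cap\QQ$. Hence $|\QQ\setminus\PP|\le|\PP\setminus\QQ|$.

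This count remains valid if each $P\in\PP$ is replaced by an $S$-path on a subset of $V(P)$. By (2) and (3), the new path still contains the vertex of $P$ in $Z$, or two ports of the cell of its segment.

For vertex-disjoint $T$-paths, give the vertices of $T$ distinct colours. For internally disjoint ones, split each $t\in T$ into vertices of degree one, all coloured $t$. For edge-disjoint ones, take the edges of $G$ as vertices, join two of them if they share an end outside $T$, and attach a leaf of colour $t$ to every edge at $t\in T$. Each $T$-path of $G$ corresponds to an $S$-path of this instance, and each $S$-path can be replaced by one of this kind on a subset of its vertices.
\end{proof}

\subsection{Shifting}
In a wave, a cell $K$ \emph{displaces} a cell $K'$ at $x$ if $K'$ has an arc to $x$ and $K$ offers $x$ a colour which is either the colour of that arc or the colour of no supplier of $x$. The \emph{closure} of a set of cells is the least superset closed under displacement. If a cell of a closure offers $\gamma$ to $x$, then by (W2) the vertex $x$ has, within the closure, either a supplier of colour $\gamma$ or two suppliers. So a closure, with the arcs from its cells, is again a wave.

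Suppose that $K_0$ is idle and that $K_0,\dots,K_m$ is a shortest sequence to $K_m$ in which each cell displaces the next. To \emph{shift} along it is to replace the arc of each $K_i$ $(i\ge1)$ by the corresponding arc from $K_{i-1}$. As the sequence is shortest, no vertex receives two new colours, so (W2) is preserved. A finite change preserves (W3). We obtain a wave with the same remainder in which $K_m$ is idle.

\begin{lemma}\label{l:one}
If $R$ is loose, then deleting one terminal, or colouring one non-terminal, leaves an unhindered instance.
\end{lemma}
\begin{proof}
Let $v$ be the vertex concerned. Suppose that the new instance has a wave with an idle cell $K_0$, and pass to the closure of $K_0$. Viewed in $R$, this is a wave except that $v$ may lack one supplier. If so, some cell offers $v$ a colour that none of its suppliers in $R$ has. Shift along a shortest sequence from $K_0$ to such a cell, which does not change the colours supplied to $v$, and give the last cell an arc to $v$. In either case $R$ has a non-empty wave, a contradiction.
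\end{proof}

\section{Waves and finite augmentations}\label{s:aug}

\subsection{Finite instances}
\begin{lemma}\label{l:finite}
Every finite instance has an optimal cover $(Z,c')$ whose cells are critical. Every maximum packing $\PP$ defines a wave on the frame $V\setminus Z$ whose arcs are loops or run along paths of $\PP$. Each terminal missed by $\PP$ lies in an idle cell of its own, and there are no other idle cells.
\end{lemma}
\begin{proof}
Choose an optimal cover maximizing $|Z|+|Z\cup\operatorname{dom}c'|$, and let $K$ be a cell with $n$ ports. Any cover of $K$ of value at most $\lfloor n/2\rfloor$ can be substituted into $(Z,c')$. By maximality, such a cover deletes no vertex and has no new port.

It follows that $n$ is odd, since otherwise we could delete a port or, if $n=0$, colour a vertex. For a port $p$, the instance $K-p$ has a perfect packing, since otherwise we could add $p$ to the deleted set of an optimal cover of $K-p$. If a non-port $w$ receives any colour $\gamma$, there is a perfect packing as well, since otherwise an optimal cover would have value at most $(n-1)/2$. This packing gives a witness with tip $w$ whose colour is not $\gamma$. So $K$ is critical.

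By optimality, each vertex of $Z$ lies on a path of $\PP$ of its own. The other paths are distributed among the cells, $(n_K-1)/2$ of them to $K$, each having a segment there. The \emph{middle} of a path is its vertex in $Z$, or else the maximal subpath in $G[K]$ containing that segment. Each cell has exactly one port, its \emph{spare}, that is not an end of a middle.

Deleting the middle of a path leaves two, possibly empty, \emph{halves}. The ports on a half are spares. From each of them the path proceeds either directly to a port of the same colour in another cell, or through non-ports to $Z$. This piece of the path, with the middles in the cell, gives an arc rooted at the spare. If the spare of a cell lies on no half, give the cell a loop at the spare, unless the spare is a terminal. In that case the spare is missed by $\PP$ and the cell stays idle. These arcs satisfy (W1)--(W3).
\end{proof}

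\begin{lemma}\label{l:count}
If a wave on $W$ in a finite instance has $m$ idle cells, then every packing misses at least $m$ terminals in $W$.
\end{lemma}
\begin{proof}
Let $r$ be the number of arcs with target outside $W$. Each non-terminal port has exactly one arc, so $|T\cap W|=\sum_K(n_K-1)+r+m$.

From each covered terminal $t\in W$, follow its path until it has traversed a segment or left $W$. Charge $t$ to the cell of the segment or to the first vertex $x$ outside $W$, respectively. A path causing a charge to $K$ uses two ports of $K$ and causes at most two charges. As $n_K$ is odd, $K$ receives at most $n_K-1$ charges. A separator receives at most two charges, and at most one if it is a terminal. Any other charged vertex $x$ has $\Lambda(x)=\{c(t)\}$, so it is not a terminal and is not charged by the other end of the path. Thus the vertices outside $W$ receive at most $r$ charges.
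\end{proof}

\subsection{Localization}
A \emph{drain} is a set of disjoint $S$-paths, stubs and rays that covers all but finitely many terminals. We require that no ray contains a terminal after its first vertex, and that all but finitely many rays start at a terminal.

A \emph{window} is a finite set $U\subseteq V$ that contains the uncovered terminals and meets every ray without a terminal, that contains or avoids each finite member of the drain, and that meets each ray in a possibly empty initial segment. Its \emph{exits} are the tips of the stubs in $U$ and the last vertices of these initial segments. A \emph{solution} in $U$ is a system in $I\cap U$ whose tips are exits. It is \emph{full} if it covers $T\cap U$.

We identify a solution with its extension to any larger window, obtained by prolonging its stubs along the rays and adding the relevant parts of the members of the drain that avoid $U$. Phrases like ``covers all terminals'' refer to the window at hand, and windows are always taken sufficiently large.

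Suppose that a drain has no stubs and we alter $I$ at finitely many vertices. Discarding the $S$-paths through these vertices and cutting rays back to tails gives a drain of the new instance, with the same large windows and exits. We do this tacitly.

\begin{lemma}[Localization]\label{l:loc}
Fix a drain and a finite set of terminals, called \emph{sources}. Call a solution \emph{basic} if the terminals it covers are exactly the non-sources. Assume that a basic solution exists, and that no solution covers all non-sources and a source.

Let $\Omega(v)$ be the set of colours of those stubs with tip $v$ that can be added to some solution so that the resulting system covers all non-sources and at least one source. Let $W=\{v:\Omega(v)\ne\emptyset\}$, and make $v$ a port of colour $\gamma$ if $\Omega(v)=\{\gamma\}$. Then the following hold.
\begin{enumerate}[label=(\alph*)]
\item $W$ is the frame of a wave in which the sources lie in distinct idle cells.
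\item The colour of each port, and two colours at each other vertex of $W$, arise from systems that cover exactly one source.
\item Call a colour $\delta$ \emph{absorbed} at $v$ if $v$ is a port of colour $\delta$, or if $v\notin W$ is adjacent to a port of colour $\delta$ or to a non-port in $W$. Attach finitely many leaves, each of which is at a vertex outside $W$ or is \emph{inner}, meaning that its colour is absorbed at its neighbour. Then no solution covers all non-sources of $I$ together with a source or an inner leaf.
\item Suppose that the drain has no stubs, and let $f$ be a non-terminal missed by a basic solution. If $f\notin W$, then $f$ has no neighbour in $W$. Deleting $f$ in this case, or making $f$ a source of its port colour if it is a port, preserves the assumptions, the set $W$ and the port colours.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix a basic solution $\QQ$ and let $U$ be a large window. Obtain $J_U$ from $I\cap U$ by attaching a leaf $d_e$ at each exit $e$ and, if $e$ is not a tip of $\QQ$, a further leaf at $d_e$. These leaves get distinct new colours. Solutions in $U$ extend to packings of $J_U$, and packings of $J_U$ restrict to solutions covering the same terminals of $I$. In particular $\QQ$ extends to a packing $\QQ_U$ that misses only the sources. By Theorem \ref{t:matroid} and our assumption, $\QQ_U$ is maximum.

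Let $\WW_U$ be the closure of the idle cells in the wave of $\QQ_U$ given by Lemma \ref{l:finite}, and let $W_U$ be its frame. Since the arcs run along $\QQ_U$, the parts of $\QQ_U$ in the remainder of $\WW_U$ form a perfect packing of that remainder.

Take any witness in a cell of $\WW_U$. Make the cell idle by shifting and choose this witness in it. In the other idle cells choose witnesses rooted at the sources. The paths of the shifted wave, completed in the remainder, form a packing of $J_U$. The arcs leading to the root of our witness, followed by its stub, form a further stub. Thus:
\begin{itemize}
\item[$(\dagger)$] for every witness in $\WW_U$ there are a packing of $J_U$ and a disjoint stub, with the tip and colour of the witness, which together cover all non-sources and exactly one source.
\end{itemize}
If the root were a new terminal, this packing would contradict our assumption. So $W_U\subseteq U$, and its ports have colours used in $I$.

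Inner leaves can be added to $\WW_U$ as idle one-vertex cells. Lemma \ref{l:count} therefore gives (c) in $U$, with $W_U$ in place of $W$. Hence a stub in $U$ as in the definition of $\Omega$ cannot end outside $W_U$ or at a port of another colour, because it could be prolonged to a suitable leaf. With $(\dagger)$, this shows that $W_U$ and its port colours are obtained from the stubs available in $U$ in the same way as $W$ is obtained from all stubs.

The available stubs increase with $U$. So for each vertex, its membership in $W_U$, its being a port and its colour are eventually the same as for $W$. Each cell of $W$ is a directed union of cells of the frames $W_U$. This proves (b) and (c).

We turn to (a). The packing $\QQ_U$ and those in $(\dagger)$ cover all new terminals. They extend along the drain to maximum packings for larger windows. A path with its middle in $W_U$ joins two terminals of $I$, since the ports there have old colours. Such a path does not change when $U$ grows, and its middle is eventually constant. Thus, for each of these packings, all but at most one of the ports of a cell $K$ of $W$ are ends of middles in $K$.

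The stub in $(\dagger)$ avoids its packing, so it enters the cell of its tip at the spare and meets no other port of that cell. With the middles it gives a witness in $K$. Hence $K$ is critical.

For $\QQ$, the arcs of $\WW_U$ to a fixed vertex are determined by the roles of finitely many vertices, so they are eventually constant, with the limiting middles as the $S$-paths of their witnesses. These limit arcs inherit (W1) and (W2). They satisfy (W3) because they are loops or run along $\QQ$. The sources are spares throughout, so their cells are distinct and idle.

For (d), choose $\QQ$ to miss $f$. Then $f$ is the target of no arc other than a loop. So if $f\notin W$, it has no neighbour in $W$, and if it is a port, it has a loop. After the change, $\WW_U$ without this loop is still a wave and still the closure of its idle cells. The perfect packing of its remainder avoids $f$. The arguments for $(\dagger)$ and (c) therefore apply unchanged, and they give both the assumptions and the same frame.
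\end{proof}

\subsection{Repairing reductions}
A \emph{partial reduction} $(\PP,R)$ of $I$ is defined like a reduction with loose remainder, with two relaxations. Finitely many terminals of $I$ may be missed by $\PP$, and finitely many terminals of $R$, the \emph{orphans}, may fail to be tips. Terminals of $I$ that lie in $R$ must still be terminals of $R$. We say that $(\PP',R')$ \emph{follows} $(\PP,R)$ if $V(R')\subseteq V(R)$ and $E(\PP)\setminus E(\PP')$ is finite.

\begin{lemma}\label{l:repair}
Let $(\PP,R)$ be a partial reduction of $I$.
\begin{enumerate}[label=(\alph*)]
\item It is followed by a partial reduction without orphans whose paths and remainder avoid the old orphans.
\item Suppose that there are no orphans and that $t$ is a missed terminal. Let $\QQ$ be a system covering $T$ such that $E(\PP)\setminus E(\QQ)$ is finite and each tip of $\QQ$ lies in $R$ or is a missed terminal other than $t$. Then $(\PP,R)$ is followed by a partial reduction without orphans that misses fewer terminals.
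\item If $I$ is unhindered, then $(\PP,R)$ is followed by a reduction to a loose instance that contains none of the orphans.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Delete an orphan from $R$. By Lemmas \ref{l:one} and \ref{l:max}, the rest has a reduction to a loose instance. Discard the paths of this reduction that contain orphans, and the stubs of $\PP$ that end on those paths. Then compose. Each remaining orphan gives rise to at most one new orphan, so we finish after finitely many such steps.

(b) Add trivial stubs at the missed terminals other than $t$. Now exactly one terminal is missed. Its path $Q\in\QQ$ meets $V(\PP)\cup V(R)$; let $x$ be the first such vertex. As long as $x$ lies on $\PP$ and Lemma \ref{l:switch}(b) applies, we switch. This never affects the added stubs, and it stops because $E(\PP)\setminus E(\QQ)$ is finite.

At the end there are two cases. If $x$ is a non-terminal of $R$, we add the stub that runs along $Q$ to $x$, and colour $x$ accordingly. Otherwise we join, and delete the tip of the lost stub from $R$ if it lies there. By Lemma \ref{l:one} the changed remainder has a reduction to a loose instance. Compose with it, and remove the added trivial stubs that are left.

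(c) Apply (a), and then (b) repeatedly. To find $\QQ$, use $\PP$ and the added trivial stubs as a drain, with $t$ as the only source. If there were no full solution, Lemma \ref{l:loc}(a) would give a wave with an idle cell. A full solution, together with the rest of the drain, serves as $\QQ$.
\end{proof}

A terminal of a loose instance is \emph{completable} if it lies on an $S$-path of some reduction to a loose instance.

\begin{lemma}\label{l:flex}
Let $A$ be a finite set of non-completable terminals of a loose instance $R$. Obtain $R^*$ by deleting some vertices of $A$ and recolouring the others arbitrarily. Then $R^*$ is good.
\end{lemma}
\begin{proof}
The trivial stubs at the terminals outside $A$, with remainder $R$, form a partial reduction of $R$ whose set of orphans is $A$. Lemma \ref{l:repair}(a) turns it into a partial reduction of $R^*$ without orphans whose remainder avoids $A$. It suffices to find, for every partial reduction $(\PP,R_1)$ of this kind, a system $\QQ$ as in Lemma \ref{l:repair}(b).

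Discard the paths of $\PP$ that meet $A$. This gives a partial reduction of $R$, which by Lemma \ref{l:repair}(c) is followed by a reduction $(\QQ,R_2)$ with $R_2$ loose. All vertices of $A$ lie on stubs of $\QQ$. After removing the stubs of the deleted ones, $\QQ$ is therefore a system in $R^*$ that covers all terminals and has its tips in $R_1$.
\end{proof}

An \emph{opening} of an instance $R$ is a triple $(\PP,R',U)$ with the following properties. The pair $(\PP,R')$ is a reduction of $R$ to a loose instance. The set $U$ is a finite union of paths of $\PP$ and of vertices outside $V(\PP)\cup V(R')$. Finally, no vertex of $U\cap V(R')$ is completable in $R'$. We call these vertices the \emph{tips} of the opening.

\begin{lemma}\label{l:run}
Let $N\prec H(\theta)$ be countable and let $R\in N$ be good. Then $R\cap N$ has a drain without stubs that covers all its terminals and has the following property. Every finite vertex set of $R\cap N$ lies in a window $U$ whose exits are the tips of some opening $(\PP,R',U)\in N$ of $R$.
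\end{lemma}
\begin{proof}
First note that a loose instance has a reduction to a loose instance avoiding any given vertex $v$. If $v$ is a non-terminal, colour it and reduce to a loose instance by Lemma \ref{l:one}. If $v$ is a terminal, start from the reduction by trivial stubs. In both cases discard the path containing $v$ and apply Lemma \ref{l:repair}(c).

Now construct reductions $(\PP_n,R_n)\in N$ of $R$ to loose instances, each obtained from the previous one by composition. For each vertex in $N$, spend one step on removing it from the remainder. For each terminal in $N$, spend one step on putting the current tip of its stub on an $S$-path, if it has a stub and this tip is completable. If the tip is not completable, then no later tip of that stub is.

The paths that meet $N$ lie in $N$. Every tip eventually leaves the remainder, so these paths converge to $S$-paths and rays, which form the drain. Given a finite set $U_0$, choose $n$ such that $U_0$ avoids $R_n$, every $S$-path of the drain meeting $U_0$ belongs to $\PP_n$, and every ray meeting $U_0$ has a non-completable tip in $R_n$. Let $U$ be the union of $U_0$ and the paths of $\PP_n$ that meet it.
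\end{proof}

\section{Partition into countable blocks}\label{s:blocks}

\subsection{Goodness is preserved on a club}
\begin{lemma}\label{l:stat}
Let $\mu$ be an uncountable regular cardinal, let $\langle M_\alpha:\alpha<\mu\rangle$ be a $\mu$-chain, and let $I\in M_0$ be good. Then $I-M_\alpha$ is good for club many $\alpha$.
\end{lemma}
\begin{proof}
A reduction in $M_0$ restricts to the complement of each $M_\alpha$, so we may assume that $I$ is loose.

We build a frame and a set of arcs in $\mu$ steps, taking unions at limits and making all choices by the fixed well-order. At step $\alpha$ we discard the vertices of the current remainder that lie in $M_\alpha$. We then add a wave of the rest whose remainder $R_\alpha$ is loose. As in Lemma \ref{l:max}, the structure after each step is a wave, except that discarded vertices may have too few suppliers.

Everything added at a step $\beta\ge\alpha$ lies outside $M_\alpha$, and the structure after a step $\beta<\alpha$ is an element of $M_\alpha$. It follows that, for every $\alpha$:
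\begin{itemize}
\item the root of an arc lies in $M_\alpha$ if and only if its target does;
\item if the chosen root of a cell lies outside $M_\alpha$, then so does the whole cell;
\item every path of a chosen witness lies inside or outside $M_\alpha$.
\end{itemize}

Call $\alpha$ \emph{bad} if after step $\alpha$ there is an idle cell or a runaway outside $M_\alpha$. If $\alpha$ is not bad, then the paths of the structure outside $M_\alpha$ form a reduction of $I-M_\alpha$ to $R_\alpha$. So suppose that the set $\Sigma$ of bad ordinals is stationary. We construct a non-empty wave in $I$.

For $\alpha\in\Sigma$ choose such an idle cell or runaway in $M_{\alpha+1}$, and call its cells the \emph{seeds}. Let $\KK_\alpha\in M_{\alpha+1}$ be the closure of the seeds, in the structure after step $\alpha$, under displacement at vertices outside $M_\alpha$. All its cells avoid $M_\alpha$. Moreover:
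\begin{equation}\label{e:closed}
\parbox{0.85\textwidth}{if $\KK_\alpha$ offers $\gamma$ to $x\notin M_\alpha$, then within $\KK_\alpha$ the vertex $x$ has a supplier of colour $\gamma$ or two suppliers.}
\end{equation}

For $x,\gamma\in M_\alpha$, say that $\alpha$ has \emph{type} $(x,\gamma)$ if $\KK_\alpha$ offers $\gamma$ to $x$. Say that it has type $(x,\infty)$ if $\KK_\alpha$ offers $x$ a colour outside $M_\alpha$. By Fodor's lemma, only a non-stationary set of $\alpha\in\Sigma$ have a type that is held by only a non-stationary set of ordinals. Remove them from $\Sigma$. Now each type of a member of $\Sigma$ is shared by unboundedly many members.

Consider the frame $\KK=\bigcup_{\alpha\in\Sigma}\KK_\alpha$ with the arcs from its cells. It can fail to be a wave only because some vertices have too few suppliers. By \eqref{e:closed}, these vertices lie in $\bigcup_\alpha M_\alpha$ and outside the cells of $\KK$. We add the missing suppliers one at a time, in at most $\mu$ steps. No step will reduce the number of suppliers of a vertex, and a supplied colour will change only at a vertex with two suppliers.

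Let $x$ still lack a supplier, and let $\gamma_0$ be the colour of its present supplier, if it has one. Some $\KK_\alpha$ offers $x$ a colour other than $\gamma_0$, and $x\in M_\alpha$ by \eqref{e:closed}. Choose $\beta\in\Sigma$ of the corresponding type, larger than all ordinals chosen before, and with $\gamma_0\in M_\beta$. Then $\KK_\beta$ also offers $x$ a colour other than $\gamma_0$.

In $M_{\beta+1}$, take a shortest displacement sequence from a seed of $\KK_\beta$ to a cell making such an offer. If the seeds come from a runaway, use it to make the first cell idle. Shift along the sequence, and give the last cell an arc to $x$. Apart from this last arc, the step changes only arcs whose roots and targets lie in $M_{\beta+1}\setminus M_\beta$. No earlier step has touched these arcs or their targets, and no arc to such a target was added after step $\beta$ of the original construction. So the step is legitimate.

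In the end (W1) and (W2) hold. Suppose that $a_0,a_1,\dots$ violates (W3). The arcs to the deficient vertices can occur only as $a_0$. So $a_1,a_2,\dots$ lie inside or outside each $M_\alpha$ together. Only finitely many non-loop arcs were changed in any one set $M_{\beta+1}\setminus M_\beta$, and none elsewhere. Hence a tail of the sequence consists of original arcs, which is impossible. Thus $I$ is not loose, a contradiction.
\end{proof}

Call a countable $N\prec H(\theta)$ \emph{clean} if $R-N$ is good for every good instance $R\in N$.

\begin{corollary}\label{c:clean}
Every countable subset of $H(\theta)$ is included in a clean member of any given club $\CC$.
\end{corollary}
\begin{proof}
Take an $\omega_1$-chain whose first model contains $\CC$ and the given set. For each good instance in one of its models, Lemma \ref{l:stat} gives a club of indices. For a limit $\alpha$ in the diagonal intersection of these clubs, $M_\alpha\cap H(\theta)$ is as required.
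\end{proof}

\subsection{Induction and singular compactness}
We define the \emph{$\CC$-blocks} of an instance $I$ inductively. Suppose that $B$ is a possibly empty disjoint union of $\CC$-blocks of $I$, that $I-B$ is good, and that $N\in\CC$ is clean and contains $I-B$. Then the vertex set of $(I-B)\cap N$ is a $\CC$-block of $I$. We call $I-B$ its \emph{ambient instance} and $N$ its \emph{submodel}.

A disjoint union of $\CC$-blocks is \emph{decomposed}. If $B$ is decomposed in $I$, then by induction every $\CC$-block of $I-B$ is a $\CC$-block of $I$.

\begin{lemma}\label{l:blocks}
The vertex set of a good instance satisfying \eqref{gch} can be partitioned into $\CC$-blocks, for every club $\CC$.
\end{lemma}
\begin{proof}
We prove the following by induction on the infinite cardinal $\lambda$. If $I$ is good and satisfies \eqref{gch}, then every $A\subseteq V$ of size at most $\lambda$ is included in a decomposed set $B$ of size at most $\lambda$ such that $I-B$ is good. For $\lambda=\omega$ this follows from Corollary \ref{c:clean}.

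Let $\lambda>\omega$. Choose a model $M^*$ that contains $I$, $A$ and $\CC$, is closed under $\lambda$-sequences, and satisfies $|M^*\cap V|\le\lambda^+$. If $|V|\le\lambda^+$, we can take $H(\Theta)$. Otherwise \eqref{gch} provides one of size $\lambda^+$. All models below are chosen inside $M^*$ and contain $I$ and $\CC$.

Take a $\lambda^+$-chain $\langle M_\delta\rangle$ of models of size $\lambda$ that covers $M^*\cap V$, with $A\subseteq M_0$. By Lemma \ref{l:stat} there is a club $D\subseteq\lambda^+$ such that $I-M_\delta$ is good for $\delta\in D$. It suffices to find $\delta\in D$ for which $V\cap M_\delta$ is decomposed.

Suppose first that $\lambda$ is regular. Build a $\lambda$-chain $\langle N_i\rangle$ with $N_i\cap\lambda\in\lambda$, together with increasing $\delta_i\in D$ such that $V\cap N_i\subseteq M_{\delta_i}$. By bookkeeping, arrange that $\bigcup_iN_i$ includes every $V\cap M_{\delta_j}$. Then $V\cap\bigcup_iN_i=V\cap M_\delta$ for $\delta=\sup_i\delta_i\in D$.

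By Lemma \ref{l:stat}, $I-N_i$ is good for all $i$ in a club of $\lambda$. Passing to its limit points, we may assume that the non-limit members of this club have cofinality $\omega$. Let $i'=\sup_ni_n$ be such a member. Put $B_0=V\cap N_i$, where $i$ is its predecessor in the club, or $B_0=\emptyset$ if it has none. By the induction hypothesis, applied in $N_{i'}$, there are sets $B_{n+1}\in N_{i'}$ of size less than $\lambda$ such that:
\begin{itemize}
\item $B_{n+1}\supseteq B_n\cup(V\cap N_{i_n})$;
\item $B_{n+1}\setminus B_n$ is decomposed in $I-B_n$;
\item $I-B_{n+1}$ is good.
\end{itemize}
Their union is $V\cap N_{i'}$. By induction along the club, $V\cap\bigcup_iN_i$ is decomposed.

Now let $\lambda$ be singular. Let $\langle\lambda_\alpha:\alpha<\operatorname{cf}\lambda\rangle$ be an increasing continuous sequence of cardinals with limit $\lambda$ and $\lambda_0\ge\operatorname{cf}\lambda$. For $n<\omega$ we choose, inside $M^*$, a column of models $L_{\alpha,n}$ and decomposed sets $B_{\alpha,n}$, with their partitions into blocks, such that:
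\begin{itemize}
\item $|L_{\alpha,n}|=\lambda_\alpha\subseteq L_{\alpha,n}$, and all earlier columns are elements of $L_{\alpha,n}$;
\item $\bigcup_\alpha L_{\alpha,n}$ includes $V\cap M_{\delta_n}$, where the $\delta_n\in D$ increase and $M_{\delta_n}$ includes the vertices occurring in the earlier columns;
\item $V\cap L_{\alpha,n}\subseteq B_{\alpha,n}$, $|B_{\alpha,n}|\le\lambda_\alpha$, and $I-B_{\alpha,n}$ is good;
\item the partition of $B_{\alpha,n}$ extends that of $B_{\alpha,n-1}$.
\end{itemize}
The last two conditions can be met by the induction hypothesis.

Put $L_\alpha=\bigcup_nL_{\alpha,n}$. Since $B_{\alpha,n}\subseteq L_{\alpha,n+1}$, the set $V\cap L_\alpha=\bigcup_nB_{\alpha,n}$ is decomposed. The sequence $\langle L_\alpha\rangle$ is increasing, because $L_{\beta,n}\in L_{\alpha,n+1}$ has size at most $\lambda_\alpha$ for $\beta\le\alpha$. It is also continuous: for limit $\alpha$, the model $L_0$ contains an enumeration of $L_{\alpha,n}$ by $\lambda_\alpha$, and each value of this enumeration lies in some $L_\beta$ with $\beta<\alpha$.

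The partition of $B_{\alpha+1,n}$ is an element of $L_\alpha$, so each of its blocks lies inside or outside $L_\alpha$. Hence $V\cap(L_{\alpha+1}\setminus L_\alpha)$ is decomposed. Therefore so is $V\cap\bigcup_\alpha L_\alpha=V\cap M_\delta$, where $\delta=\sup_n\delta_n\in D$.
\end{proof}

\section{Turning a ray into a path}\label{s:ray}

\begin{theorem}\label{t:ray}
Let $I$ be unhindered, and fix a drain without stubs that covers all terminals. Then every terminal $u$ lies on an $S$-path of some full solution.
\end{theorem}

Suppose that $u$ does not, and call its colour \emph{red}. We shall construct a wave with an idle cell.

\subsection{The tree}
For a finite set $F$ of non-terminals write $F^+=F\cup\{u\}$. Call $v\notin F^+$ \emph{$F$-blocked} if $I-F^+$ with a red leaf at $v$ has no full solution. Such a vertex stays blocked when $F$ grows. If $G[F^+]$ is connected and $v$ has a neighbour in $F^+$, then
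\begin{equation}\label{e:fail}
\parbox{0.85\textwidth}{no full solution of $I-F^+$ with a red leaf at $v$ has this leaf on an $S$-path,}
\end{equation}
since the leaf could be replaced by a path from $u$ through $F$. So if such a $v$ is not $F$-blocked, then it is a non-terminal and $I-F^+-v$ has a full solution.

We grow a set $X$ by transfinite recursion, starting with $X=\emptyset$. Each vertex of $X$ receives a \emph{parent}, which is $u$ or an earlier vertex of $X$ and is adjacent to it. A finite set $F\subseteq X$ is \emph{closed} if $F^+$ contains the parents of its elements. As long as some vertex outside $X\cup\{u\}$ has a neighbour in this set and is not $F$-blocked for any closed $F\subseteq X$, we add it to $X$.

At the end, every vertex outside $X\cup\{u\}$ with a neighbour in this set is $F$-blocked for some closed $F$. Since $u$ starts a ray of the drain, $I-u$ has a full solution. By induction on $|F|$, so does $I-F^+$ for every closed $F$.

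\begin{claim}\label{cl:two}
Let $F$ be closed, and let $v_1,v_2\notin F^+$ be distinct vertices with neighbours in $F^+$. Suppose that $I-F^+$ with red leaves at $v_1$ and $v_2$ has a full solution $\QQ$ in which both leaves lie on $S$-paths. Then $v_1$ and $v_2$ are $F$-blocked.
\end{claim}
\begin{proof}
Call a solution \emph{active} if it misses exactly one terminal and has a leaf on a stub. If the claim fails, then by \eqref{e:fail} an active solution exists. Work in a window that contains it and $\QQ$, and is so large that no exit lies on an $S$-path of $\QQ$. Choose an active $\PP$ with the fewest edges outside $\QQ$. Let $P$ be its stub at the leaf $\ell$, and let $\ell'$ be the other leaf. As $P$ ends at an exit, it has an edge outside $\QQ$. Let $t$ be the missed terminal and $Q\in\QQ$ its path.

Suppose that $Q$ avoids $\PP$ or first meets it outside $P$. By minimality we cannot switch. So adding $Q$, or joining, gives a full solution that contains $P$ and has no new edges outside $\QQ$. Delete $P$. By \eqref{e:fail}, $\ell'$ lies on a stub, so the result is active. This contradicts minimality.

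Hence $Q$ first meets $\PP$ at a vertex $x\in P$. Replace $\ell Px$ by $tQx$. The result misses only $\ell$, so $\ell'$ lies on a stub by \eqref{e:fail}, and the result is active. By minimality all edges of $\ell Px$ belong to $\QQ$. Thus $Q=tQx\cup xP\ell$, and in particular $t\ne\ell'$. Now replace $P$ by $Q$ in $\PP$ and delete the stub of $\ell'$. This contradicts \eqref{e:fail}.
\end{proof}

\begin{claim}\label{cl:double}
Let $F$ be closed and let $t,t'\in F^+$ be distinct. Delete the other vertices of $F^+$ and colour $t,t'$ red. Then no full solution has both $t$ and $t'$ on $S$-paths.
\end{claim}
\begin{proof}
Suppose that there is such a solution, and let $t'$ be the later of the two vertices. Let $F_0^+$ consist of $t$ and the proper ancestors of $t$ and $t'$. Attach red leaves at $t'$ and at the neighbour of $t$ on its path. By Claim \ref{cl:two}, $t'$ is $F_0$-blocked. But $F_0$ is a closed set of vertices earlier than $t'$, which contradicts the choice of $t'$.
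\end{proof}

\subsection{Compatible frames}
For closed $F$, obtain $H_F$ from $I$ by colouring $F$ red and deleting all edges from $F^+$ to vertices outside $F^+$ that are not $F$-blocked. Take $F^+$ as the set of sources.

\begin{claim}
$H_F$ satisfies the assumptions of Lemma \ref{l:loc}.
\end{claim}
\begin{proof}
A full solution of $I-F^+$ is basic. Suppose that a solution $\QQ$ covers all non-sources and a source $t$. Start from a basic solution and switch towards $\QQ$, beginning with $t$ and continuing with whichever terminal has just become uncovered. The process ends by joining or by adding a path of $\QQ$. We obtain a solution that covers all non-sources, $t$, and at most one more source.

If two sources are covered, then by Claim \ref{cl:double} one of them lies on a stub, which we delete. So we may assume that exactly one source is covered. The next vertex on its path is $F$-blocked, by the definition of $H_F$. Replacing the source by a leaf at that vertex gives a contradiction.
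\end{proof}

Let $\Omega_F$ and $W_F$ be given by Lemma \ref{l:loc} for $H_F$.

\begin{claim}\label{cl:nbr}
Let $F$ be closed and let $v\notin F^+$ have a neighbour in $F^+$.
\begin{enumerate}[label=(\roman*)]
\item If $v\in W_F$, then $v$ is $F$-blocked.
\item If $F'=F\cup\{f\}$ is closed, $v\ne f$, and $\Omega_{F'}(v)$ contains a colour other than red, then $v$ is $F$-blocked.
\item If $F\cup\{v\}$ is closed, then $\Omega_F(v)$ contains no colour other than red.
\end{enumerate}
\end{claim}
\begin{proof}
If $v$ is a red port of $W_F$, then it is $F$-blocked by Lemma \ref{l:loc}(c). In all other cases to be considered, Lemma \ref{l:loc}(b) gives a system that has a non-red stub with tip $v$ and covers exactly one source $t$. A red leaf at $v$ turns this stub into an $S$-path. If $t$ lay on a stub, then deleting that stub would contradict \eqref{e:fail}. So $t$ lies on an $S$-path.

For (iii), this contradicts Claim \ref{cl:double}. For (i) and (ii), apply Claim \ref{cl:two}, placing the second leaf at $f$ if $t=f$, and otherwise at the neighbour of $t$ on its path.
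\end{proof}

By (i), $W_F$ induces the same graph in $I$ as in $H_F$, so it is a frame in $I$.

\begin{claim}\label{cl:comp}
Let $F$ and $F'=F\cup\{f\}$ be closed, where $f\notin F$. Then every cell of $W_F$ is a cell of $W_{F'}$, with the same ports and colours. If $f\in W_F$, then all neighbours of $f$ outside $F'^+$ are $F'$-blocked.
\end{claim}
\begin{proof}
Some basic solution of $H_F$ misses $f$. If $f\in W_F$, then it is a red port by Claim \ref{cl:nbr}(iii), and we make it a source. Otherwise we delete it. By Lemma \ref{l:loc}(d) the assumptions and the frame are preserved. In the first case the assumptions give the last statement of the claim. In both cases every system in the changed instance is a system in $H_{F'}$. Therefore $W_F\subseteq W_{F'}$, non-ports remain non-ports, and the colour of each port $v$ of $W_F$ lies in $\Omega_{F'}(v)$.

Next we show that
\begin{equation}\label{e:abs}
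\text{if $\delta$ is absorbed at $v$ with respect to $W_F$, then }\Omega_{F'}(v)\subseteq\{\delta\}.
\end{equation}
For $v\in F'^+$ the colour $\delta$ must be red, and \eqref{e:abs} is clear. Otherwise suppose that a system in $H_{F'}$ puts a colour other than $\delta$ into $\Omega_{F'}(v)$. Prolong its stub to a leaf of colour $\delta$ at $v$. If the system covers $f$, prolong the path of $f$ to a red leaf at $f$. If it uses an edge $tw$ with $t\in F^+$ that is missing from $H_F$, then $w\notin W_F$ by Claim \ref{cl:nbr}(i), and we replace $t$ by a red leaf at $w$. The resulting solution contradicts Lemma \ref{l:loc}(c) for $H_F$.

By \eqref{e:abs}, ports keep their colours. So each cell $K$ of $W_F$ lies in a cell of $W_{F'}$. It remains to consider an edge $wv$ with $w\in K$ and $v\in W_{F'}\setminus K$. If this edge belongs to $H_F$, then \eqref{e:abs} shows that $w$ and $v$ are ports of $W_{F'}$ of the same colour. If it does not, then $w\in F^+$ and $v$ is not $F$-blocked. In this case $v=f$ or Claim \ref{cl:nbr}(ii) applies, so both ends are red ports of $W_{F'}$.
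\end{proof}

\subsection{Uniting the waves}
By Claim \ref{cl:comp}, $W=\bigcup_FW_F$ is a frame in $I$ whose cells are the cells of the frames $W_F$. Write $\Lambda_F$ for the function $\Lambda$ of $W_F$ in $H_F$. Each edge at $X\cup\{u\}$ belongs to $H_F$ for all large $F$. So the function $\Lambda$ of $W$ in $I$ is given by $\Lambda(x)=\bigcup_F\Lambda_F(x)$.

Let $A_F$ consist of the arcs of the wave on $W_F$ given by Lemma \ref{l:loc}(a), together with a loop at each vertex of $F$. In $I$, this set satisfies (W1), (W3), and (W2) with $\Lambda_F$ in place of $\Lambda$. A cell that meets $F^+$ has no non-loop arc in $A_F$, and the cell of $u$ has no arc at all.

Call $t\in X$ \emph{bounded} if $t\in W_F$ for some closed $F$ not containing $t$. Add the missing ancestors of $t$, and then $t$ itself, to $F$ one at a time. By Claim \ref{cl:comp} we obtain a closed set $F(t)$ such that all edges at $t$ belong to $H_{F'}$ whenever $F'\supseteq F(t)$.

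For every closed $F_0$ choose closed sets $F_0\subseteq F_1\subseteq\cdots$ such that $F(t)\subseteq F_{n+1}$ for each bounded $t\in F_n$. Concatenate all these sequences into one well-ordered list. We go through the list and select arcs. When we reach $F$, let $\Lambda^-(x)$ be the union of the earlier sets $\Lambda_{F'}(x)$, together with $c(x)$ if $x\in T$. Select the arcs of $A_F$ to $x$ whose colours are not in $\Lambda^-(x)$, as long as $x$ has fewer than two suppliers. By induction, $x$ then has $\min(2,|\Lambda^-(x)\cup\Lambda_F(x)|)$ suppliers, of distinct colours. So (W2) holds in the end.

For (W1), suppose that at $F$ we select an arc of colour $\gamma$ from $K$ to $x$, and that $K$ is a cell of $W_{F'}$ for an earlier $F'$. Since $\gamma\notin\Lambda_{F'}(x)$, the arc is not a loop, and the edge from its tip $w$ to $x$ is missing from $H_{F'}$. By Claim \ref{cl:nbr}(i), $w\in F'^+$. As the arc is not a loop, $K$ avoids $F^+$. Hence $w\in F'\setminus F$ is bounded, and $F'$ belongs to an earlier sequence than $F$. The next term of that sequence includes $F(w)$, so $\gamma\in\Lambda^-(x)$, a contradiction. Thus a cell can receive an arc only when it first appears.

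Finally, consider the root of an arc selected at $F$. It is a terminal of $I$, or it is supplied by its arc in $A_F$, or it was supplied earlier. So a sequence violating (W3) would eventually stay in one set $A_F$, which is impossible.

We have constructed a wave in which the cell of $u$ is idle. This contradiction proves Theorem \ref{t:ray}.\qed

\section{Proof of the Perfect packing theorem}\label{s:proof}

\subsection{Pieces}
Fix a club $\CC_0$ all of whose members have the form $M\cap H(\theta)$ for a countable model $M$. We may assume that the given instance uses no natural number as a colour. We call the natural numbers \emph{auxiliary} colours and all other colours \emph{ordinary}.

Let $J$ be a good instance with ordinary colours that satisfies \eqref{gch}. Let $\mathfrak A$ be the smallest class containing $J$ and closed under the following operations:
\begin{enumerate}[label=(A\arabic*)]
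\item passing to the remainder of a reduction;
\item deleting a disjoint union of $\CC_0$-blocks;
\item deleting countably many vertices, or recolouring finitely many terminals.
\end{enumerate}
Each $R\in\mathfrak A$ has only finitely many terminals of auxiliary colour. They therefore lie in every $N\prec H(\theta)$ containing $R$.

A \emph{piece} is obtained as follows. Take a good $R\in\mathfrak A$ and a clean $N\in\CC_0$ containing $R$. In $R\cap N$, rename the auxiliary colours injectively to ordinary colours that do not belong to $N$. A \emph{tiling} is a reduction of $J$ together with a partition of its remainder into sets that induce pieces. By Lemma \ref{l:blocks}, a tiling exists.

\begin{lemma}\label{l:past}
Let $R\in\mathfrak A$. For club many countable sets $Y$, the instance $J-Y$ has a reduction whose remainder is partitioned into pieces and the set $V(R)\setminus Y$, the latter inducing $R-Y$.
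\end{lemma}
\begin{proof}
We use induction on the construction of $R$, always requiring $Y$ to contain the terminals of auxiliary colour. For (A1), let each path of the reduction lie inside or outside $Y$, and compose with the paths outside $Y$. For (A2), let each block lie inside or outside $Y$. The blocks outside $Y$ induce pieces, since their ambient instances belong to $\mathfrak A$. For (A3), let $Y$ contain the vertices concerned.
\end{proof}

\begin{lemma}\label{l:piece}
Let a piece arise from $R$ and $N$, and let $(\PP,R',U)\in N$ be an opening of $R$. In $R'\cap N$, rename the auxiliary colours as in the piece. Then delete some tips of the opening and give the others arbitrary ordinary colours. The result is a piece.
\end{lemma}
\begin{proof}
Make the same deletions and recolourings in $R'$, but represent each colour outside $N$ by an auxiliary one. Use the auxiliary colour that already stands for it, if there is one, and a new one otherwise. The resulting instance belongs to $N$ and to $\mathfrak A$, and it is good by Lemma \ref{l:flex}.
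\end{proof}

\subsection{Covering one more terminal}
\begin{lemma}\label{l:step}
Given a tiling, finitely many of its $S$-paths and a terminal $t$ of $J$, there is a tiling that contains these paths and has $t$ on an $S$-path.
\end{lemma}
\begin{proof}
We may assume that $t$ starts a stub. Its tip $u$ lies in a piece, arising from $R$ and $N$, say. After composing with the restriction to $N$ of a reduction of $R$ that belongs to $N$, we may also assume that $R$ is loose.

Consider the following statement about an opening $(\PP,R',U)$ of $R$ with $u\in U$, a finite set $\Gamma$ of colours, a countable set $Y\supseteq U$ and a club $\CC$.
\begin{itemize}
\item[$(\star)$] The instance $R-Y$ has a partition into $\CC$-blocks with the following property. For finitely many of the blocks there are openings $(\PP_j,R_j',U_j)$ of their ambient instances, belonging to their submodels, such that the subinstance of $R$ on $U\cup\bigcup_jU_j$ has a system $\QQ$ covering all its terminals. The terminal $u$ lies on an $S$-path of $\QQ$, and every tip of $\QQ$ is a tip of one of the openings. Each terminal in $\bigcup_jU_j$ has its colour in $\Gamma$ or outside $Y$.
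\end{itemize}

We first show that, for every $\CC$, statement $(\star)$ holds with $Y=N$ for some opening and some $\Gamma$ in $N$. As $N$ is clean, $R-N$ is good, so Lemma \ref{l:blocks} partitions it into $\CC$-blocks. Apply Lemma \ref{l:run} to $R\cap N$ and to each block. The union of the drains obtained is a drain of $R$ to which Theorem \ref{t:ray} applies. So there is a full solution with $u$ on an $S$-path. Enlarge its window so that its parts in $N$ and in the finitely many blocks it meets come from openings. Let $\Gamma$ consist of those colours of terminals in the window that belong to $N$.

Since $N$ is countable and countably many clubs intersect in a club, one choice of the opening and of $\Gamma$ in $N$ works for all $\CC$. Fix it, and let $\mathbf S$ be the set of all countable $Y\subseteq H(\theta)$ for which $(\star)$ holds for every $\CC$. Write $N=M\cap H(\theta)$ with $M$ a countable model. Then $\mathbf S\in M$ and $N\in\mathbf S$. As $N$ lies in every club that belongs to $M$, the set $\mathbf S$ is stationary.

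We can therefore choose $Y\in\mathbf S$ such that:
\begin{itemize}
\item $Y$ includes $N$, the given $S$-paths, the stub of $t$, and the colours that replace auxiliary ones in our piece;
\item each path and each piece of the tiling lies inside or outside $Y$;
\item the conclusion of Lemma \ref{l:past} holds for $R$ and $Y$.
\end{itemize}
Keep the tiling inside $Y$, and use the reduction from Lemma \ref{l:past} outside $Y$. This gives a reduction of $J$ whose remainder is partitioned into pieces and $V(R)\setminus Y$. Let $I^*$ be the part of this remainder on our piece and on $V(R)\setminus Y$. It is the subinstance of $R$ on these vertices, with the auxiliary colours renamed.

Now apply $(\star)$ with $\CC=\CC_0$. The terminals covered by $\QQ$ have, in $R$, colours in $N$ or outside $Y$, whereas the new names lie in $Y\setminus N$. So the renaming keeps their colours distinct, and $\QQ$ is a system in $I^*$. Add to $\QQ$ the following paths:
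\begin{itemize}
\item the paths of $\PP$ that lie in $N$ and avoid $U$;
\item the paths of each $\PP_j$ that lie in its block and avoid $U_j$;
\item trivial stubs at the terminals of all other blocks.
\end{itemize}

This is a reduction of $I^*$. Its remainder consists of those other blocks, the part of $R'$ in $N$, and the parts of the instances $R_j'$ in their blocks. Here a tip of an opening is recoloured if it is a tip of $\QQ$, and deleted otherwise. The ambient instances of the blocks belong to $\mathfrak A$ by (A3) and (A2). So by Lemma \ref{l:piece} all these parts are pieces. Composing the two reductions gives the required tiling.
\end{proof}

\begin{corollary}\label{c:trace}
If $M$ is a countable model containing $J$ and $\CC_0$, then $J\cap M$ has a perfect packing.
\end{corollary}
\begin{proof}
Enumerate the terminals of $J\cap M$ as $t_0,t_1,\dots$. By Lemma \ref{l:step} and elementarity there are tilings in $M$ such that the $n$-th one has $t_n$ on an $S$-path and keeps the paths of $t_0,\dots,t_{n-1}$. These paths lie in $M$ and form a perfect packing.
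\end{proof}

\begin{proof}[Proof of Theorem \ref{t:perfect}]
Let $I$ be good. Choose a club $\CC$ whose members have the form $M\cap H(\theta)$ for countable models $M$ containing $\CC_0$. By Lemma \ref{l:blocks}, $V$ can be partitioned into $\CC$-blocks. Each block induces $J\cap M$ for such a model $M$ and a good induced subinstance $J\in M$ of $I$. By Corollary \ref{c:trace} each block has a perfect packing, and their union is a perfect packing of $I$.
\end{proof}

\section{Outlook}\label{s:out}
We expect that Theorem \ref{t:main} holds in ZFC. Condition \eqref{gch} served only to choose the model $M^*$ in Lemma \ref{l:blocks}, so that a $\lambda$-chain could be made to end at a good point of a $\lambda^+$-chain. The following statement would therefore settle Conjecture \ref{c:Joo} completely. The first case we cannot handle is $|V|=\aleph_3$.

\begin{conjecture}
Lemma \ref{l:blocks} holds without assumption \eqref{gch}.
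\end{conjecture}

Mader's theorem is a special case of the min-max theorem for non-zero paths in group-labelled graphs \cite{CG}. We conjecture that this theorem has a structural infinite version as well.

\end{document}
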